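\documentclass[12pt]{article}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\ga}{\mathsf{a}}
\newcommand{\gb}{\mathsf{b}}
\newcommand{\gc}{\mathsf{c}}
\newcommand{\gt}{\mathsf{t}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Out}{Out}
\newcommand{\prf}[1]{\medskip\noindent\textit{Proof of #1}.\ }
\newcommand{\prfend}{\hfill$\square$\medskip}

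\begin{document}
\title{Symmetries and volumes of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\selectlanguage{french}
\begin{abstract}
En toute dimension $n\geq2$, le volume minimal d'une vari\'et\'e hyperbolique dont le groupe d'isom\'etries est un groupe fini $G$ est de l'ordre de $|G|\cdot\rk G$. Pour $n\geq4$, le logarithme du nombre de ces vari\'et\'es de volume au plus $V$ est de l'ordre de $(V/|G|)\log V$.
\end{abstract}

\selectlanguage{english}
\begin{abstract}
In every dimension $n\geq2$, we show that the least volume of a hyperbolic $n$-manifold with a given finite isometry group $G$ has order of magnitude $|G|\cdot\rk G$, where $\rk G$ is the least number of generators. This order is attained by arithmetic manifolds, compact or not, with any prescribed action of $G$ on the orientation. It is attained within a given commensurability class if and only if the lattices of that class are large.

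For $n\geq4$, we show that the logarithm of the number of such manifolds of volume at most $V$ has order $(V/|G|)\log V$, uniformly in $G$. To this end we prove that there are at most $W^{CW}$ hyperbolic $n$-orbifolds of volume at most $W$.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we determine, up to factors depending only on the dimension, how small a hyperbolic manifold with a given isometry group can be. All hyperbolic manifolds and orbifolds below are connected, complete and of finite volume. The rank $\rk G$ of a group is its least number of generators, with the convention that the trivial group has rank one.

Every finite group $G$ is the isometry group of a hyperbolic $n$-manifold. This is due to Greenberg \cite{Gr} for $n=2$, to Kojima \cite{Ko} for $n=3$ (see also \cite{FM}), and to Belolipetsky and Lubotzky \cite{BL} for all $n$, following the work of Long and Reid \cite{LR} on asymmetric manifolds. The examples of \cite{BL} are non-arithmetic. Belolipetsky and Cheetham-West \cite{BC} have recently obtained arithmetic ones in every dimension. These theorems do not include a bound on the volume, and \cite[\S5]{BL} asks for estimates on the infimum $f(n,G)$ of the possible volumes. In dimension four, Kolpakov and Slavich \cite{KS} constructed explicit non-compact arithmetic examples and obtained
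\[
c\,|G|\ \leq\ f(4,G)\ \leq\ C\,|G|\,(\rk G)^2 .
\]
We close the gap between these bounds, and do so in all dimensions.

\begin{teo}\label{teo:volume}
For every $n\geq2$ there are constants $c,C>0$ such that, for every finite group $G$,
\[
c\,|G|\rk G\ \leq\ f(n,G)\ \leq\ C\,|G|\rk G .
\]
More precisely, every hyperbolic $n$-manifold with a faithful isometric action of $G$ has volume at least $c\,|G|\rk G$. There are both compact and non-compact arithmetic hyperbolic $n$-manifolds $M$ such that $\Isom M\cong G$ acts freely and $\Vol M\leq C\,|G|\rk G$.
\end{teo}

The lower bound is a direct consequence of a result of \cite{BGLS}, and the work lies in the upper bound. We can also prescribe the orientation. The case of index two below answers a question of P.~M.~Neumann \cite[\S5.3]{BL}.

\begin{teo}\label{teo:orientation}
The manifolds $M$ of Theorem~\ref{teo:volume} can be chosen non-orientable. Given a subgroup $G^+\leq G$ of index one or two, they can also be chosen orientable, with an isomorphism $\Isom M\to G$ that takes $\Isom^+M$ onto $G^+$.
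\end{teo}

A group is \emph{large} if it has a finite-index subgroup that maps onto a non-abelian free group. This property decides in which commensurability classes the optimal bound holds.

\begin{teo}\label{teo:class}
Let $\Gamma<\Isom\Hn$ be a lattice, $n\geq2$. The following are equivalent.
\begin{enumerate}
\item The group $\Gamma$ is large.
\item There is a constant $C$ such that, for every finite group $G$, some orientable manifold $M$ commensurable with $\Hn/\Gamma$ has $\Isom M=\Isom^+M\cong G$, acting freely, and $\Vol M\leq C\,|G|\rk G$.
\item There is a constant $C$ such that every finite two-generator group $G$ acts faithfully by isometries on a manifold commensurable with $\Hn/\Gamma$ of volume at most $C\,|G|$.
\end{enumerate}
\end{teo}

All lattices are large for $n=2$, and also for $n=3$ \cite{Ag,CLR}. In any dimension, the arithmetic lattices of simplest type and the Gromov--Piatetski-Shapiro lattices are large \cite{Lu2}.

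Next, let $\rho_G(V)$ be the number of isometry classes of hyperbolic $n$-manifolds $M$ with $\Isom M\cong G$ and $\Vol M\leq V$. By Theorem~\ref{teo:volume} it vanishes for $V<c\,|G|\rk G$. We estimate it from a constant multiple of this threshold onwards.

\begin{teo}\label{teo:count}
For every $n\geq4$ there are constants $c,C>0$ such that, for every finite group $G$ and every $V\geq C\,|G|\rk G$,
\[
V^{\,cV/|G|}\ \leq\ \rho_G(V)\ \leq\ V^{\,CV/|G|}.
\]
\end{teo}

Super-exponential growth of $\rho_G$ for $n=4$ is the subject of \cite[Theorem~1.5]{KS}. That theorem is stated as $\rho_G(V)\geq C^{\,V\log V}$ with $C>1$ independent of $G$. Our upper bound shows that the constant there must depend on $G$.

Since $\Isom M$ need not act freely, the upper bound requires counting orbifolds.

\begin{teo}\label{teo:orbifolds}
For every $n\geq4$ there is a constant $C$ such that, for all $W\geq2$, there are at most $W^{CW}$ hyperbolic $n$-orbifolds of volume at most $W$, up to isometry.
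\end{teo}

This bound was proved for manifolds by Burger, Gelander, Lubotzky and Mozes \cite{BGLM}, who also showed that it is sharp up to the value of $C$. For arithmetic orbifolds it is due to Belolipetsky, Gelander, Lubotzky and Shalev \cite{BGLS}; see also \cite[\S13]{Ge}. We know of no earlier proof for all orbifolds.

\begin{cor}\label{cor:generic}
For every $n\geq4$ there is an integer $k$ such that, among hyperbolic $n$-manifolds of volume at most $V$, the proportion of those with $|\Isom M|\leq k$ tends to one as $V\to\infty$.
\end{cor}

It is asked in \cite[\S5]{BL} whether one can take $k=1$. We do not settle this, nor whether every lattice is large. Unlike the construction of \cite{KS}, ours does not come with an explicit building block.

The paper is organised as follows. In Section~\ref{sec:free} we choose a suitable free quotient of a large lattice. In Section~\ref{sec:block} we use it to produce a single manifold, the building block, with a family of covers that are indexed by labelled graphs and have no isometries other than those of the graphs. Encoding isometries by combinatorial data follows the strategy of \cite{FM,KS}, while the use of free quotients goes back to \cite{BL}. In Section~\ref{sec:graphs} we construct graphs with given symmetries and prove Theorems~\ref{teo:volume}--\ref{teo:class}. Section~\ref{sec:orbifolds}, which is independent of the construction, proves Theorem~\ref{teo:orbifolds}. The last section proves Theorem~\ref{teo:count} and Corollary~\ref{cor:generic}.

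\section{Lattices and their free quotients}\label{sec:free}

We identify $H=\Isom\Hn$ with the group of linear maps preserving the form $q=-x_0^2+x_1^2+\dots+x_n^2$ and the upper sheet of the hyperboloid $q=-1$. We put $o=(1,0,\dots,0)$. For $\Gamma\leq H$, we write $\Gamma^+$ for its orientation-preserving subgroup, which consists of the elements of determinant one. All free groups below have finite rank, unless they are described as free products.

We use the following standard facts, for which see \cite{Rag,Rat}. A lattice is finitely presented, residually finite and virtually torsion-free. It has finitely many conjugacy classes of torsion elements and of cusp groups, and its normaliser is a lattice. If $\Gamma$ is a torsion-free lattice, then $\Isom(\Hn/\Gamma)=N_H(\Gamma)/\Gamma$. By the Borel density theorem, a closed subgroup of $H$ containing a lattice is discrete or contains $H^+$. Also, a non-trivial normal subgroup of a lattice has Zariski closure containing $H^+$, and hence spans the matrix algebra $M_{n+1}(\R)$.

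We also need the following result \cite[Theorem~1.5]{BGLS}, applied to $\Lambda^+$: there is a constant $C_0=C_0(n)$ such that
\begin{equation}\label{eq:rank}
\rk\Lambda\leq C_0\Vol(\Hn/\Lambda)\qquad\text{for every lattice }\Lambda<H.
\end{equation}

\subsection{Three lemmas}

The first lemma lets us treat arithmetic and non-arithmetic lattices together. A related finiteness property of maximal lattices is used in \cite{BC}.

\begin{lemma}\label{lem:finite}
Let $\Gamma$ be a lattice and let $K<H$ span $M_{n+1}(\R)$. Then $\{g\in H: gKg^{-1}\leq\Gamma\}$ is a finite union of cosets $\Gamma g$.
\end{lemma}

\begin{proof}
Choose a finite spanning set $S\subset K$ and put $r=\max_{s\in S}d(o,so)$. If $gKg^{-1}\leq\Gamma$, the elements of $gSg^{-1}$ lie in $\Gamma$, move $go$ by at most $r$, and have no common fixed point at infinity. At a point deep enough in a cusp, all elements of $\Gamma$ with displacement at most $r$ fix the cusp point. So, after multiplying on the left by an element of $\Gamma$, we may assume that $g$ lies in a fixed compact set. There are then finitely many possibilities for the tuple $(gsg^{-1})_{s\in S}$. This tuple determines $g$, since $H$ contains no non-trivial scalar.
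\end{proof}

Let $\phi:\Gamma\to F$ be an epimorphism from a lattice onto a non-abelian free group. Let $L(\phi)$ be the set of all $g\in H$ such that
\[
g\gamma g^{-1}\in\Gamma\quad\text{and}\quad\phi(g\gamma g^{-1})=\phi(\gamma)
\]
for all $\gamma$ in some finite-index subgroup of $\Gamma$. This is a group normalised by $\Gamma$. Since finite-index subgroups of $F$ have trivial centraliser, $L(\phi)\cap\Gamma=\ker\phi$. The next proof uses the harmonic form argument of Koberda and Mj \cite{KM}; see \cite{FML} for a more general theorem.

\begin{lemma}\label{lem:discrete}
The group $\Gamma L(\phi)$ is a lattice.
\end{lemma}

\begin{proof}
Cusp groups are virtually abelian, so their images in $F$ are cyclic. Up to conjugacy, let $\langle w_1\rangle,\dots,\langle w_s\rangle$ be the non-trivial ones. Choose $F'\lhd F$ of finite index $m$ such that each $w_i$ has order at least $s$ in $F/F'$. The intersections of $F'$ with the conjugates of the $\langle w_i\rangle$ form at most $m$ conjugacy classes of cyclic subgroups of $F'$, while $\rk F'>m$. Hence some non-zero homomorphism $\chi:F'\to\Z$ vanishes on all of them.

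Let $\Delta$ be a torsion-free orientation-preserving subgroup of finite index in $\phi^{-1}(F')$. The class $\chi\circ\phi\in H^1(\Hn/\Delta;\R)$ is non-zero and vanishes on the cusps, so it is represented by a compactly supported closed form. Its harmonic projection $\omega$ is a closed, co-closed $L^2$ form with the same periods.

On a complete manifold of finite volume, such a form is determined by its periods. Indeed, suppose that $du$ is $L^2$ and co-closed. The bounded truncations $u_j$ of $u$ lie in $W^{1,2}$, where compactly supported functions are dense. So $\langle du,du_j\rangle=0$, and $du=0$ in the limit.

Lift $\omega$ to $\Hn$. For $g\in L(\phi)$, the forms $\omega$ and $g^*\omega$ descend to a common finite cover of $\Hn/\Delta$, where they have the same periods. So $g^*\omega=\omega$. The stabiliser of $\omega$ is closed and contains $\Delta$. It does not contain $H^+$, because $\omega\neq0$, so it is discrete. Thus $\Delta L(\phi)$ is discrete, and it has finite index in $\Gamma L(\phi)$.
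\end{proof}

Congruence quotients with trivial centraliser appear in \cite[\S4]{BL}. We need a version that also detects the orientation.

\begin{lemma}\label{lem:quotient}
Let $\Lambda$ be a lattice and $1\neq L\lhd\Lambda$. There is an epimorphism $\pi:\Lambda\to Q$ onto a finite group such that $\ker\pi$ is torsion-free and orientation-preserving, and $\pi(L)$ has trivial centraliser in $Q$.
\end{lemma}

\begin{proof}
Write each element of a finite generating set of $\Lambda$ as a product of reflections in vectors $v$ with $q(v)=1$. Let $R\subset\R$ be the ring generated by
\begin{itemize}
\item $1/2$ and the coordinates of these vectors;
\item the inverse of the determinant of a basis of $M_{n+1}(\R)$ contained in $L$;
\item the inverse of a non-zero entry of $\gamma-I$, for one $\gamma$ in each conjugacy class of non-trivial torsion elements.
\end{itemize}
This ring is finitely generated, so by the Artin--Lang theorem it has a homomorphism to a real number field $k$. Infinitely many primes of $k$ are inert in $k(\sqrt{-1})$. We thus obtain a homomorphism from $R$ to a finite field $\mathbb F$ of odd characteristic in which $-1$ is not a square.

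Let $\pi:\Lambda\to \mathrm O(q,\mathbb F)$ be the induced map, and $Q$ its image. The kernel is torsion-free and consists of matrices of determinant one. Since $\pi(L)$ spans $M_{n+1}(\mathbb F)$, its centraliser in $\mathrm O(q,\mathbb F)$ is $\{\pm I\}$. Every element of $Q$ has trivial spinor norm, being a product of reflections in vectors with $q(v)=1$. The element $-I$ is the product of the reflections in the coordinate vectors, so its spinor norm is the non-square $-1$. Hence $-I\notin Q$.
\end{proof}

\subsection{Admissible pairs}

\begin{defn}\label{defn:admissible}
A pair $(\Gamma_0,K_0)$ is \emph{admissible} if $\Gamma_0$ is a torsion-free lattice, $K_0\leq\Gamma_0^+$ is a non-trivial normal subgroup of $\Gamma_0$, the quotient $\Gamma_0/K_0$ is free of rank at least three, and
\begin{itemize}
\item[$(*)$] every $g\in H$ that normalises $\Gamma_0^+$ and $K_0$, and acts trivially on $\Gamma_0^+/K_0$, lies in $K_0$.
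\end{itemize}
\end{defn}

\begin{prop}\label{prop:admissible}
Let $\Gamma$ be a lattice with an epimorphism $\phi$ onto a non-abelian free group $F$. There is an admissible pair with $\Gamma_0=\Gamma_0^+$ commensurable with $\Gamma$. If $\Gamma\neq\Gamma^+$, there is also one with $\Gamma_0\neq\Gamma_0^+$ commensurable with $\Gamma$.
\end{prop}

\begin{proof}
We may assume that $\ker\phi\neq1$: pass to the preimage of an index three subgroup of $F$ and kill one free generator. As the index is odd, this does not affect whether $\Gamma=\Gamma^+$.

Put $L=L(\phi)$ and $\Lambda=\Gamma L$. Then $\phi$ extends to the lattice $\Lambda$, with kernel $L$. Apply Lemma~\ref{lem:quotient} to $L^+\lhd\Lambda$, and put $K_0=L\cap\ker\pi$. This is a normal subgroup of $\Lambda$, of finite index in the infinite group $L$.

Choose $F_0\leq F$ of odd index and of rank $m>|Q|^2+2$, and lift a basis of $F_0$ to $y_1,\dots,y_m\in\Lambda$. If $\Gamma\neq\Gamma^+$, then $\phi^{-1}(F_0)=\langle L,y_1,\dots,y_m\rangle$ is not orientation-preserving, so we may choose the lifts so that one of them reverses the orientation.

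Some $|Q|+1$ of the lifts have the same image in $Q$, say $y_1,\dots,y_{|Q|+1}$. For $2\leq i\leq|Q|+1$, the elements $y_1^{-1}y_i$ lie in $\ker\pi$ and so preserve the orientation. Multiply these $y_i$ on the right by elements of $L^+$, so that the images of the $y_1^{-1}y_i$ exhaust $\pi(L^+)$. Now let
\[
\Gamma_0=\langle K_0,y_1,\dots,y_m\rangle .
\]
Then $\phi$ induces an isomorphism $\Gamma_0/K_0\cong F_0$. So $\Gamma_0$ is torsion-free and has finite index in $\Lambda$. By construction $\pi(\Gamma_0^+)\supset\pi(L^+)$.

Let $g$ be as in $(*)$. Then $g\in L$, by the definition of $L(\phi)$. Also $\pi(g)$ centralises $\pi(\Gamma_0^+)$, so $\pi(g)=1$ and $g\in K_0$. Thus both $(\Gamma_0,K_0)$ and $(\Gamma_0^+,K_0)$ are admissible.
\end{proof}

The next statement supplies the examples that we need. Its proof is a variation on the use of totally geodesic hypersurfaces in \cite{Lu2}.

\begin{prop}\label{prop:reflection}
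A lattice containing a reflection has a finite-index subgroup that contains an orientation-reversing element and maps onto a non-abelian free group.
\end{prop}

\begin{proof}
Let $r$ be a reflection, $\Delta$ a torsion-free normal subgroup of finite index, and $\Gamma=\Delta\langle r\rangle$. The product of two reflections of $\Gamma$ lies in $\Delta$, so distinct mirrors are disjoint. Let $R$ be the subgroup generated by the reflections of $\Gamma$, and let $\Gamma_P$ be the stabiliser of a chamber $P$. Then $\Gamma=R\rtimes\Gamma_P$, and $R$ is the free product of the groups of order two generated by the reflections in the walls of $P$. Being normal in a lattice, $R$ is not virtually cyclic. So there are at least three wall reflections $r_1,r_2,r_3$.

Choose $N\lhd\Gamma$ of finite index such that the cosets $r_iN$ are distinct, and let $E=\langle e_1,e_2,e_3\mid e_i^2=1\rangle$. Send a wall reflection to $e_i$ if it lies in $r_iN$, and to $1$ if it lies in none of these cosets. This assignment is invariant under conjugation by $\Gamma_P\cap N$, so it defines an epimorphism $R\rtimes(\Gamma_P\cap N)\to E$. The kernel of the map $E\to(\Z/2)^2$ taking the $e_i$ to the three non-zero elements is free of rank three. Its preimage contains $r_1r_2r_3$, and is the required subgroup.
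\end{proof}

\section{The building block}\label{sec:block}

Fix an admissible pair $(\Gamma_0,K_0)$, and put $F_0=\Gamma_0/K_0$ and $F_0^+=\Gamma_0^+/K_0$. The orientation character of $\Gamma_0$ factors through $F_0$. In this section we prove the following.

\begin{prop}\label{prop:block}
There are a finite-index subgroup $\Gamma_1\leq\Gamma_0$ and an epimorphism $\psi$ from $\Gamma_1$ onto the free group $F_4=\langle\ga,\gb,\gc,\gt\rangle$, with kernel $K$, such that:
\begin{enumerate}
\item if $g\in H$ and $gKg^{-1}\leq\Gamma_1$, then $g\in\Gamma_1$;
\item the elements of $K$ and the preimages of $\ga,\gb,\gc$ preserve the orientation, while the preimages of $\gt$ reverse it if and only if $\Gamma_0\neq\Gamma_0^+$.
\end{enumerate}
\end{prop}

We call $\mathcal B=\Hn/\Gamma_1$ the \emph{building block}.

\subsection{A subgroup with prescribed normaliser}

We need two theorems on a non-abelian free group $F$ and an odd prime $p$.
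\begin{itemize}
\item[(A)] An automorphism of $F$ that preserves every normal subgroup of $p$-power index is inner \cite{Lu1}; see also \cite[Theorem~2.1]{BL}.
\item[(B)] A finite-order element of $\Out F$ acting trivially on $H_1(F;\Z/p)$ is trivial. This combines Minkowski's lemma with the theorem of Baumslag and Taylor \cite{BT} that the kernel of the action of $\Out F$ on $H_1(F;\Z)$ is torsion-free.
\end{itemize}
The use of (A) with several primes is taken from \cite[\S3]{BL}. Let $\mathcal N_p$ be the family of normal subgroups of $\Gamma_0$ that lie between $K_0$ and $\Gamma_0^+$ and have $p$-power index in $\Gamma_0^+$.

\begin{lemma}\label{lem:Np}
If $p$ is odd and $g\in H$ normalises every member of $\mathcal N_p$, then $g\in\Gamma_0$.
\end{lemma}

\begin{proof}
The family contains $\Gamma_0^+$. Its intersection is $K_0$, because free groups are residually $p$. So $g$ normalises both of these groups.

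Suppose that there is $\tau\in\Gamma_0\setminus\Gamma_0^+$. It acts as an involution on $H_1(F_0^+;\Z/p)$. Its two eigenspaces correspond to members of $\mathcal N_p$, so $g$ preserves them, and $[g,\tau]$ acts trivially on this homology group. Since $N_H(\Gamma_0^+)/\Gamma_0^+$ is finite, (B) shows that $[g,\tau]$ induces an inner automorphism of $F_0^+$. By $(*)$ we get $[g,\tau]\in\Gamma_0^+$. So in all cases $g$ normalises $\Gamma_0$.

Let $N\lhd\Gamma_0$ contain $K_0$ and have $p$-power index. Then $N^+\in\mathcal N_p$, and $N/N^+$ is the unique Sylow $2$-subgroup of $\Gamma_0/N^+$. Hence $g$ normalises $N$. By (A), $g$ induces an inner automorphism of $F_0$, and $(*)$ gives $g\in\Gamma_0$.
\end{proof}

\begin{lemma}\label{lem:P}
There is a subgroup $P$ with $K_0\leq P\leq\Gamma_0^+$, of odd index in $\Gamma_0^+$, such that $N_H(P)=\Gamma_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:finite}, the elements $g\notin\Gamma_0$ with $gK_0g^{-1}\leq\Gamma_0$ form finitely many cosets $\Gamma_0g_i$. Put $m_i=[\Gamma_0^+:\Gamma_0^+\cap g_i^{-1}\Gamma_0^+g_i]$, and choose distinct odd primes $p_i$ greater than all those $m_j$ that are finite. By Lemma~\ref{lem:Np}, some $P_i\in\mathcal N_{p_i}$ is not normalised by $g_i$. Let $P=\Gamma_0^+\cap\bigcap_iP_i$, which is normal in $\Gamma_0$.

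If $N_H(P)\neq\Gamma_0$, then some $g_i$ normalises $P$. In this case $P\leq\Gamma_0^+\cap g_i^{-1}\Gamma_0^+g_i$, so $m_i$ divides $[\Gamma_0^+:P]$, and hence $m_i=1$. Comparing covolumes, we see that $g_i$ normalises $\Gamma_0^+$. The group $\Gamma_0^+/P$ is nilpotent, and $P_i/P$ is the product of its Sylow subgroups for the primes other than $p_i$. So $g_i$ normalises $P_i$, a contradiction.
\end{proof}

\subsection{Constructing the block}

\prf{Proposition~\ref{prop:block}}
Let $\Gamma'$ be the preimage in $\Gamma_0$ of a Sylow $2$-subgroup of $\Gamma_0/P$. It has odd index in $\Gamma_0$, and $\Gamma'^+=P$.

By Lemma~\ref{lem:finite}, the elements $g\notin\Gamma_0$ with $gK_0g^{-1}\leq P$ form finitely many cosets $Ph_1,\dots,Ph_s$. The group $D_j=P\cap h_j^{-1}Ph_j$ contains $K_0$. It is a proper subgroup of $P$, since otherwise $h_j$ would normalise $P$. Fix a prime $\nu>[\Gamma_0:\Gamma']+s+10$ that exceeds all those indices $[P:D_j]$ that are finite.

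\medskip\noindent\textit{The lattice $\Gamma_1$.}
The group $F_0$ acts on the right on $X'=\Gamma'\backslash\Gamma_0$, with base point $v_0$. Choose a basis $x,y,z,\dots$ of $F_0$ in which $x$ and $y$ preserve the orientation. Let $O_x$ and $O_y$ be the cycles of $x$ and $y$ through $v_0$, of lengths $m_x$ and $m_y$. In $X_1=X'\times\{1,\dots,\nu\}$ consider the sets
\[
\widetilde O_x=\{(v_0,1)\}\cup\big((O_x\setminus\{v_0\})\times\{2\}\big),\qquad
\widetilde O_y=\{(v_0,1)\}\cup\big((O_y\setminus\{v_0\})\times\{3\}\big).
\]
Lift $x$ to a permutation of $X_1$ whose cycles are $\widetilde O_x$, the rest of the preimage of $O_x$, and the full preimages of the other cycles of $x$. Lift $y$ in the same way, using $\widetilde O_y$. Lift $z$ so that the preimage of each of its cycles is a single cycle, and lift the remaining generators arbitrarily.

The resulting action is transitive, by the choice of the lift of $z$. Let $\Gamma_1$ be the stabiliser of $(v_0,1)$ in $\Gamma_0$, and put $F_1=\Gamma_1/K_0$. Then $\Gamma_1$ has odd index in $\Gamma_0$, and $[P:\Gamma_1^+]=\nu$. By the choice of $\nu$,
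\begin{equation}\label{eq:notD}
\Gamma_1^+\not\leq D_j\qquad(j=1,\dots,s).
\end{equation}

Put $u_1=x^{m_x}$ and $u_2=y^{m_y}$. All cycles of $x$ other than $\widetilde O_x$ have length at least $\nu-1>m_x$, and similarly for $y$. So $(v_0,1)$ is the only common fixed point of $u_1$ and $u_2$. In the Schreier graph of $X_1$ these two elements are embedded loops meeting only at the base point, so they belong to a basis of $F_1$.

\medskip\noindent\textit{The map $\psi$.}
The basis has more than $s+10$ elements. By Nielsen moves that keep $u_1$ and $u_2$, we may assume that it contains at most one orientation-reversing element. There is such an element exactly when $\Gamma_0\neq\Gamma_0^+$, and we then call it $\gt$. Let $B$ be the set of the other basis elements.

Mark $u_1$ and $u_2$. For each $j$, mark an element of $B$ whose normal closure in $F_1$ is not contained in $D_j/K_0$, if there is one. Suppose that for some indices $j$ there is none. By \eqref{eq:notD}, we are then in the case $\Gamma_0\neq\Gamma_0^+$. Since $\Gamma_1^+/K_0$ is generated by $\gt^2$ and by conjugates of elements of $B$, we have $\gt^2\notin D_j/K_0$ for all these $j$. Take an unmarked $w\in B$, replace it in the basis by $w\gt^2$, and mark the new element. It lies in none of these $D_j/K_0$.

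At most $s+3$ elements have been marked. Choose unmarked $\ga,\gb,\gc\in B$, and a fourth one $\gt$ if $\Gamma_0=\Gamma_0^+$. Let $\psi$ kill $K_0$ and all the other basis elements. Then (2) holds. Moreover, $K\not\leq D_j$ for every $j$, and $K/K_0$ contains $u_1$ and $u_2$.

To prove (1), suppose that $gKg^{-1}\leq\Gamma_1$. As $K$ preserves the orientation, $gKg^{-1}\leq P$. If $g\notin\Gamma_0$, then $g\in Ph_j$ for some $j$, which gives $K\leq D_j$, a contradiction. So $g\in\Gamma_0$, and $K$ fixes the point $(v_0,1)g$ of $X_1$. This point must be $(v_0,1)$, so $g\in\Gamma_1$.
\prfend

\section{Hyperbolic manifolds from graphs}\label{sec:graphs}

A finite transitive right $F_4$-set $X$ is the same as a finite connected directed graph with edges labelled $\ga,\gb,\gc,\gt$, in which exactly one edge of each label enters and leaves each vertex. Let $\Gamma_X$ be the preimage under $\psi$ of a point stabiliser, and put $M_X=\Hn/\Gamma_X$. This is a cover of $\mathcal B$ of degree $|X|$.

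\begin{prop}\label{prop:functor}
The isometries $M_X\to M_{X'}$ correspond bijectively, and compatibly with composition, to the isomorphisms of $F_4$-sets $X\to X'$. The group $\Isom M_X$ acts freely on $M_X$.
\end{prop}

\begin{proof}
An isometry lifts to $g\in H$ with $g\Gamma_Xg^{-1}=\Gamma_{X'}$. As $K\leq\Gamma_X$, Proposition~\ref{prop:block} gives $g\in\Gamma_1$. So every isometry is an isomorphism of covers of $\mathcal B$, and both claims follow from covering theory.
\end{proof}

If $\mathcal B$ is orientable, then so is $M_X$, and all its isometries preserve the orientation. If $\mathcal B$ is non-orientable, then by Proposition~\ref{prop:block}(2) the orientations of $M_X$ correspond to the functions $\sigma:X\to\{\pm1\}$ that are invariant under $\ga,\gb,\gc$ and change sign under $\gt$.

\subsection{Symmetries of a graph}

\begin{prop}\label{prop:many}
Let $G$ be a finite group and $k\geq6\rk G$ an integer. There are at least $(k|G|)^{k/6}$ pairwise non-isometric manifolds $M_X$ of volume $k\,|G|\Vol\mathcal B$ with $\Isom M_X\cong G$.

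If $\mathcal B$ is non-orientable, they can all be chosen non-orientable. In that case, given a subgroup $G^+$ of index two, they can also all be chosen orientable with $\Isom^+M_X$ corresponding to $G^+$.
\end{prop}

\begin{proof}
If a subgroup $G^+$ of index two is given, fix $\tau\in G\setminus G^+$. Otherwise put $G^+=G$ and $\tau=1$. Fix generators $s_1,\dots,s_e$ of $G^+$, with $e\leq2\rk G$. Choose the remaining elements $s_i\in G^+$, $i\in\Z/k$, arbitrarily. Also choose a permutation $\beta$ of $\Z/k$ that fixes $0$ and permutes the other elements in a single cycle. Let $F_4$ act on $X=G\times\Z/k$ by
\[
(g,i)\ga=(g,i+1),\quad (g,i)\gb=(g,\beta(i)),\quad (g,i)\gc=(gs_i,i),\quad (g,i)\gt=(g\tau,i).
\]
On $G\times\{0\}$ the elements $\ga^i\gc\ga^{-i}$ and $\gt$ act as right multiplication by $s_i$ and by $\tau$. So the action is transitive. The group $G$ acts on $X$ by automorphisms, through left multiplication.

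Consider an isomorphism between two such $F_4$-sets. It preserves $G\times\{0\}$, which is the fixed set of $\gb$. After composing with an element of $G$, we may assume that it fixes $(1,0)$. It commutes with $\gt$ and with $\ga^i\gc\ga^{-i}$ for $1\leq i\leq e$, so it is the identity on $G\times\{0\}$. It commutes with $\ga$, so it is the identity. Hence the automorphism group of $X$ is $G$, and different choices give non-isomorphic $F_4$-sets. Their number is
\[
(k-2)!\,|G^+|^{k-e}\ \geq\ (2k)^{k/6}\,|G^+|^{k/6}\ \geq\ (k|G|)^{k/6},
\]
since $k\geq6$ and $e\leq k/3$. Now apply Proposition~\ref{prop:functor}.

Suppose that $\mathcal B$ is non-orientable. If $\tau=1$, then $\gt$ has fixed points, so $M_X$ is non-orientable. If $\tau\notin G^+$, let $\sigma(g,i)$ be $1$ for $g\in G^+$ and $-1$ otherwise. This is an orientation, and it is preserved exactly by $G^+$.
\end{proof}

\subsection{The minimal volume}

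\prf{Theorems~\ref{teo:volume} and~\ref{teo:orientation}}
If $G$ acts faithfully by isometries on $M$, then $M/G=\Hn/\Lambda$ for a lattice $\Lambda$ that maps onto $G$. By \eqref{eq:rank}, $\rk G\leq C_0\Vol M/|G|$. This is the lower bound.

For the upper bound, take the arithmetic lattice of integral automorphisms of $q$, or that of $-\sqrt2\,x_0^2+x_1^2+\dots+x_n^2$ over $\Z[\sqrt2]$. The first is non-uniform and the second is uniform. Both contain the reflection $x_1\mapsto-x_1$. By Propositions~\ref{prop:reflection}, \ref{prop:admissible} and~\ref{prop:block}, each of the two commensurability classes contains an orientable and a non-orientable building block. These four blocks depend only on $n$. Apply Proposition~\ref{prop:many} with $k=6\rk G$.
\prfend

\prf{Theorem~\ref{teo:class}}
The implication (1)$\Rightarrow$(2) follows from Propositions~\ref{prop:admissible}, \ref{prop:block} and~\ref{prop:many}, and (2)$\Rightarrow$(3) is clear.

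Assume (3). For $n\leq3$ every lattice is large \cite{Ag,CLR}, so let $n\geq4$. Let $N_2$ be the free group of rank two, and let $N_{i+1}$ be generated by the commutators and the $i$-th powers of elements of $N_i$. Each finite group $N_2/N_i$ is a quotient of a lattice of covolume at most $C$ that is commensurable with $\Gamma$. By Wang's theorem, or by Theorem~\ref{teo:orbifolds}, there are finitely many such lattices up to conjugacy. So one of them, $\Lambda$, maps onto $N_2/N_i$ for infinitely many $i$, and hence for all $i$.

Lackenby \cite[Theorem~1.2]{La} proved that a finitely presented group $\Lambda$ is large if it has finite-index normal subgroups $A_i\geq A_i'\geq A_i''$ with $A_i/A_i'$ abelian and
\[
\lim_i\frac{\log[A_i:A_i']}{[\Lambda:A_i]}=\infty,\qquad\limsup_i\frac{\rk(A_i'/A_i'')}{[\Lambda:A_i']}>0 .
\]
Take the preimages of $N_i,N_{i+1},N_{i+2}$ under an epimorphism $\Lambda\to N_2/N_{i+2}$. Since $N_i/N_{i+1}\cong(\Z/i)^{[N_2:N_i]+1}$, the first ratio is at least $\log i$ and the second is at least one. So $\Lambda$ is large, and therefore so is $\Gamma$.
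\prfend

\section{Hyperbolic orbifolds of bounded volume}\label{sec:orbifolds}

In this section $n\geq4$, and $\Lambda<H$ is a lattice of covolume at most $W$, where $W\geq2$. The letters $c,C$ denote positive constants that depend only on $n$ and may change from one occurrence to the next. We shall show that $\Lambda$ is determined by $O(W)$ matrices, each known only up to an error $W^{-C}$.

For $\gamma\in H$ put $d_\gamma(x)=d(x,\gamma x)$, $\ell(\gamma)=\inf d_\gamma$ and
\[
h_\gamma=\cosh d_\gamma-\cosh\ell(\gamma).
\]
This is a smooth non-negative function. If $\gamma$ is not parabolic, its zero set $\Sigma_\gamma$ is the fixed subspace or the axis of $\gamma$. Let $\Sigma\subset\Sigma_\gamma$ be a $\gamma$-invariant totally geodesic subspace, and let $x(t)=p\cosh t+u\sinh t$ be a ray leaving $\Sigma$ orthogonally. Computing in the hyperboloid model, we get
\begin{equation}\label{eq:h}
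h_\gamma(x(t))=\big(\cosh\ell(\gamma)-\langle u,\gamma u\rangle\big)\sinh^2t .
\end{equation}

By the Margulis lemma, there is $\varepsilon_0\in(0,1]$, depending only on $n$, such that the group $\Lambda_x$ generated by $\{\gamma\in\Lambda:d_\gamma(x)\leq\varepsilon_0\}$ is elementary. That is, $\Lambda_x$ is finite, or preserves a geodesic, or lies in a cusp group. By the theorems of Jordan and Bieberbach \cite[\S\S5.4, 7.5]{Rat}, a discrete group of Euclidean isometries has an abelian subgroup of index bounded in terms of the dimension, which in the crystallographic case consists of translations. So there is $J=J(n)$ with the following properties.
\begin{itemize}
\item In a cusp group, the translations form a subgroup of index at most $J$.
\item A discrete subgroup of $H$ that is finite or preserves a geodesic has a subgroup of index at most $J$ contained in a \emph{standard} group. By this we mean a conjugate of a maximal torus of $\mathrm{SO}(n)$, or of the product of $\R$ with a maximal torus of $\mathrm{SO}(n-1)$.
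\end{itemize}
Standard groups have dimension $\lfloor n/2\rfloor$ or $1+\lfloor(n-1)/2\rfloor$, which is at most $n-2$. This is where we need $n\geq4$.

\subsection{Short elements}

For a non-parabolic $\gamma$, let $\lambda(\gamma)$ be the maximum of $\ell(\gamma)$ and of the absolute values of its rotation angles, taken in $[-\pi,\pi]$. Let $\lambda_0$ be the minimum of $\lambda$ over the non-trivial non-parabolic elements of $\Lambda$. It is attained, since only finitely many conjugacy classes of such elements have $\ell$ below a given bound. If $A\leq\Lambda$ lies in a standard group, its elements are $\lambda_0$-separated in the coordinates given by translation length and angles. Hence
\begin{equation}\label{eq:packing}
\#\{\gamma\in A:\ell(\gamma)\leq2\}\leq C\min(\lambda_0,1)^{-(n-2)} .
\end{equation}
For manifolds, estimates of the following kind go back to \cite{Re}.

\begin{lemma}\label{lem:short}
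We have $\lambda_0\geq c/W$. Consequently, elliptic elements of $\Lambda$ have order at most $W^C$, and loxodromic elements have $\ell\geq W^{-C}$.
\end{lemma}

\begin{proof}
The second statement follows from the first by applying \eqref{eq:packing} to $\langle\gamma^2\rangle$. For the first, we may assume that $\lambda_0$ is smaller than a suitable constant. Take $\gamma$ with $\lambda(\gamma)=\lambda_0$, and put $\Sigma=\Sigma_\gamma$ and $\gamma_1=\gamma^{J!}$. Then $\Sigma_{\gamma_1}=\Sigma$, and $\Sigma$ has codimension at least two. The element $\gamma$ is loxodromic or has order greater than $J$, so it lies in no cusp group.

By \eqref{eq:h}, we have $d_\gamma\leq\varepsilon_0$ on the $t$-neighbourhood of $\Sigma$, where $e^t=c/\lambda_0$. Fix $x\in\Sigma$, and let $U$ be the set of points of this neighbourhood whose projection to $\Sigma$ is within $\varepsilon_0/2$ of $x$. Then
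\[
\Vol U\geq c\,e^{(n-1)t}\geq c\,\lambda_0^{-(n-1)} .
\]

Fix $y\in U$. We bound the number of $\beta\in\Lambda$ with $\beta y\in U$. The group $\Lambda_y$ contains $\gamma$, so it has a subgroup of index at most $J$ in a standard group. For each such $\beta$ we have $\beta^{-1}\gamma\beta\in\Lambda_y$, so $\beta^{-1}\gamma_1\beta$ lies in this standard group. A standard group is diagonalisable over $\mathbb C$, and so contains at most $(n+1)!$ conjugates of $\gamma_1$.

If $\beta$ and $\beta'$ give the same conjugate, then $\beta'\beta^{-1}$ commutes with $\gamma_1$ and so preserves $\Sigma$. It takes $\beta y\in U$ to $\beta'y\in U$, so it moves $x$ by at most $\varepsilon_0$. The group $\Lambda_x$ also has a subgroup $A$ of index at most $J$ in a standard group. Two elements of one coset of $A$ that move $x$ by at most $\varepsilon_0$ differ by an element of $A$ with $\ell\leq2$. By \eqref{eq:packing}, at most $C\lambda_0^{-(n-2)}$ elements move $x$ by at most $\varepsilon_0$.

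Thus the projection $U\to\Hn/\Lambda$ has multiplicity at most $C\lambda_0^{-(n-2)}$, and $W\geq c/\lambda_0$.
\end{proof}

\subsection{The thick part}

Put $\varepsilon=\varepsilon_0/2$ and $\eta=\cosh2\varepsilon-\cosh\varepsilon$, so that $\eta\geq\cosh\varepsilon-1$. Let $\calS$ be the set of non-trivial $\gamma\in\Lambda$ that have $\ell(\gamma)\leq\varepsilon$ and do not have $-1$ as an eigenvalue. If $\gamma\in\calS$ and $h_\gamma(x)\leq\eta$, then $d_\gamma(x)\leq\varepsilon_0$. Define the $\Lambda$-invariant sets
\[
Y=\{x:h_\gamma(x)\geq\eta\text{ for all }\gamma\in\calS\},\qquad
\Omega=\{x:h_\gamma(x)>0\text{ for all }\gamma\in\calS\}.
\]
The set $Y$ is closed and $\Omega$ is open.

At each cusp point, consider the open horoball on which some non-trivial translation of the cusp group has displacement less than $\varepsilon$. These horoballs are pairwise disjoint and disjoint from $Y$. Shrink each of them by distance $3$, and let $Z$ be the complement of the smaller horoballs. Then $Z$ is a deformation retract of $\Hn$, and it contains the $3$-neighbourhood of $Y$. The $J!$-th power of a parabolic element is a translation, so
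\begin{equation}\label{eq:parabolic}
d_\gamma(x)\geq c\qquad\text{if $\gamma\in\Lambda$ is parabolic and $d(x,Z)\leq3$.}
\end{equation}

Let $\|\cdot\|$ be the Euclidean operator norm, so that $\|g\|=\|g^{-1}\|=e^{d(o,go)}$ for $g\in H$. For $x=go$ put $\|\gamma\|_x=\|g^{-1}\gamma g-I\|$, which does not depend on the choice of $g$. This number bounds from above both $d_\gamma(x)$ and the distance from $1$ to any eigenvalue of $\gamma$.

\begin{lemma}\label{lem:counts}
If $y\in Y$, then $\|\gamma\|_y\geq\varepsilon$ for all non-trivial $\gamma\in\Lambda$, and at most $C$ elements of $\Lambda$ move $y$ by at most $20$. If $z\in Z$, then at most $W^C$ elements move $z$ by at most $20$.
\end{lemma}

\begin{proof}
If $\gamma\neq1$ and $\|\gamma\|_y<\varepsilon$, then $\gamma\in\calS$ and $h_\gamma(y)<\cosh\varepsilon-1\leq\eta$, so $y\notin Y$. For $z\in Z$, Lemma~\ref{lem:short} and \eqref{eq:parabolic} give $\|\gamma\|_z\geq c/W$ for all $\gamma\neq1$. The matrices $g^{-1}\gamma g$ with $d_\gamma(go)\leq20$ therefore form a $c$-separated, respectively $(c/W)$-separated, subset of a fixed bounded set. The two counts follow.
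\end{proof}

The next lemma is a quantitative form of the deformation used in \cite[\S2]{BGLS}.

\begin{lemma}\label{lem:flow}
There is a flow $\Phi_t$ on $\Omega$, defined for all $t\geq0$ and of speed at most one, such that
\[
h_\gamma(\Phi_tx)\geq\min\{\eta,\,e^th_\gamma(x)\}\qquad(\gamma\in\calS,\ x\in\Omega).
\]
In particular $\Phi_t(Y)\subset Y$.
\end{lemma}

\begin{proof}
For $x\in\Omega$, the set $\calS_x=\{\gamma\in\calS:h_\gamma(x)\leq\eta\}$ is finite and generates an elementary group. If $\calS_x$ is not empty, we claim that there is a unit vector at $x$ along which each $\log h_\gamma$, $\gamma\in\calS_x$, has derivative at least $2$.

If the group is finite, let $\Sigma$ be a point that it fixes. If it is infinite and preserves a geodesic, let $\Sigma$ be that geodesic; no element of $\calS$ reverses it, as this would give an eigenvalue $-1$. In both cases $\Sigma\subset\Sigma_\gamma$ for all $\gamma\in\calS_x$, so $x\notin\Sigma$. By \eqref{eq:h}, the derivative in the direction away from $\Sigma$ is $2\coth t\geq2$. If the group lies in a cusp group, use the upper half-space model with the cusp point at infinity. Then $h_\gamma(w,y)=|\gamma w-w|^2/2y^2$, and the derivative in the downward direction is $2$. This proves the claim.

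For $x'$ near $x$ we have $\calS_{x'}\subset\calS_x$. So a partition of unity gives a smooth vector field on $\Omega$, of norm at most one, along which $\log h_\gamma$ has derivative at least one wherever $h_\gamma\leq\eta$. Its flow satisfies the stated inequality. Forward trajectories have bounded speed and stay in closed subsets of $\Hn$ contained in $\Omega$, so they exist for all time.
\end{proof}

We write $B(z,r)$ for the closed ball.

\begin{lemma}\label{lem:paths}
There are a set $\Omega_1$ with $Y\subset\Omega_1\subset\Omega$ and a time $T\leq C\log W$ such that, for every $z\in Z$:
\begin{enumerate}
\item the ball $B(z,1)$ meets $\Omega_1$;
\item any two points of $\Omega_1\cap B(z,3)$ are joined by a path in $\Omega\cap B(z,3)$ that $\Phi_T$ maps into $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For non-parabolic $\gamma\in\calS$, the subspace $\Sigma_\gamma$ has codimension at least two. By \eqref{eq:h} and Lemma~\ref{lem:short},
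\begin{equation}\label{eq:compare}
W^{-C}\sinh^2d(x,\Sigma_\gamma)\ \leq\ h_\gamma(x)\ \leq\ 3\sinh^2d(x,\Sigma_\gamma).
\end{equation}
By Lemma~\ref{lem:counts}, at most $m=W^C$ of these subspaces meet $B(z,5)$. The $s$-neighbourhood of a hyperplane meets $B(z,1)$ in volume at most $Cs$. So we can fix $s=W^{-C}$ such that, for any $2m$ hyperplanes, some point of $B(z,1)$ is at distance at least $s$ from all of them.

Let $\Omega_1$ be the set of points at distance at least $s$ from all these $\Sigma_\gamma$, with $\gamma$ ranging over the non-parabolic elements of $\calS$. Then (1) holds. If $s$ is small enough, $Y\subset\Omega_1$ by \eqref{eq:compare}.

Let $p,p'\in\Omega_1\cap B(z,3)$. For each $\Sigma_\gamma$ meeting $B(z,5)$, choose a hyperplane $\Pi_\gamma$ containing $\Sigma_\gamma$ and $p$, and another one containing $\Sigma_\gamma$ and $p'$. Take $w\in B(z,1)$ at distance at least $s$ from all these hyperplanes. If $y$ lies on the segment $[p,w]$ at distance $r$ from $p$, then
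\[
d(y,\Sigma_\gamma)\geq s-r,\qquad
\sinh d(y,\Pi_\gamma)=\frac{\sinh r\,\sinh d(w,\Pi_\gamma)}{\sinh d(p,w)}\geq\frac{rs}{\sinh4}.
\]
Hence $d(y,\Sigma_\gamma)\geq cs^2$, and the same holds on $[w,p']$. By \eqref{eq:compare} and \eqref{eq:parabolic}, we have $h_\gamma\geq W^{-C}$ along $[p,w]\cup[w,p']$ for all $\gamma\in\calS$. Lemma~\ref{lem:flow} now gives (2).
\end{proof}

\subsection{A graph that determines the orbifold}

Choose a maximal family of points $x_1,\dots,x_k\in Y$ whose $\Lambda$-orbits are pairwise at distance at least one. The open balls of radius $1/2$ about them have disjoint images in $\Hn/\Lambda$, each of volume at least $c$ by Lemma~\ref{lem:counts}. So $k\leq CW$.

Let $\calG$ be the graph with vertex set $\Lambda\times\{1,\dots,k\}$, where the vertex $(\gamma,i)$ has \emph{position} $\gamma x_i$. We draw a directed edge from one vertex to another whenever their positions are at distance at most $3$. Paths may traverse edges in either direction. Distances and diameters in $\calG$ refer to positions in $\Hn$.

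The group $\Lambda$ acts freely on $\calG$. By Lemma~\ref{lem:counts}, a unit ball contains the positions of at most $C$ vertices. So $\calG/\Lambda$ has at most $CW$ edges, and a ball of radius $r$ contains the positions of at most $Ce^{(n-1)r}$ vertices.

Every point of $Y$ is within distance one of a vertex. Consequently a path in $Y$ can be \emph{shadowed}: any two vertices within distance one of its respective endpoints are joined by an edge path whose vertices are within distance one of the path.

\begin{prop}\label{prop:simply}
The graph $\calG$ is connected. Its fundamental group is normally generated by embedded cycles of diameter at most $R=C\log W$.
\end{prop}

\begin{proof}
Mapping edges to geodesic segments gives a map $\calG\to Z$. Since $Z$ is contractible, the image of an edge loop $\alpha$ bounds a singular disc in $Z$. Triangulate the disc so that the vertices of $\alpha$ are vertices of the triangulation, and each triangle has image of diameter at most one.

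For a vertex $p$ of the triangulation with image $z_p$, choose $\hat z_p\in\Omega_1\cap B(z_p,1)$. Take $\hat z_p=z_p$ if $p$ is a vertex of $\alpha$. By Lemma~\ref{lem:paths}, $\Phi_T(\hat z_p)\in Y$, and we choose a vertex $v_p$ of $\calG$ within distance one of this point. For an edge $pp'$ of the triangulation, join $\hat z_p$ to $\hat z_{p'}$ as in Lemma~\ref{lem:paths}(2), apply $\Phi_T$, and shadow the result. This gives an edge path from $v_p$ to $v_{p'}$ within distance $T+4$ of $z_p$. So every triangle gives a loop of diameter at most $2T+10$. The boundary of the disc gives a loop $\alpha'$, which is a product of conjugates of these loops.

Join each vertex $p$ of $\alpha$ to $v_p$ by shadowing the trajectory $\Phi_t(z_p)$, $0\leq t\leq T$, which lies in $Y$. Then $\alpha$ and $\alpha'$ differ by one loop for each edge of $\alpha$, of diameter at most $2T+20$. Finally, every edge loop is a product of conjugates of embedded cycles contained in it. This proves the second claim. The same construction, applied to a path in $Z$ between the positions of two vertices, proves the first.
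\end{proof}

\prf{Theorem~\ref{teo:orbifolds}}
Choose $g_i\in H$ with $g_io=x_i$. An edge $e$ of $\calG/\Lambda$ from $i$ to $j$ corresponds to an element $\gamma\in\Lambda$ with $d(x_i,\gamma x_j)\leq3$. Label it by the matrix $A_e=g_i^{-1}\gamma g_j$, of norm at most $e^3$, and label its reverse by $A_e^{-1}$. The product of the labels along a loop based at $i$ lies in $g_i^{-1}\Lambda g_i$. Since $\calG$ is connected, we obtain an epimorphism
\[
\theta:\pi_1(\calG/\Lambda,1)\to g_1^{-1}\Lambda g_1
\]
with kernel $\pi_1(\calG)$.

Let $\delta=W^{-C_1}$, with $C_1$ to be chosen. The \emph{code} of $\Lambda$ consists of $k$ and the list of the edges of $\calG/\Lambda$, each given by its two endpoints and its label. The entries of the labels are rounded so finely that labels with the same rounding differ by at most $\delta$ in norm. There are at most $CW$ edges and at most $W^C$ possibilities for each, so there are at most $W^{CW}$ codes. It remains to show that, for $C_1$ large, lattices $\Lambda$ and $\Lambda'$ with the same code are conjugate.

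Identify their quotient graphs. Corresponding labels differ by at most $\delta$, and so do their inverses, because inversion in $H$ is transposition followed by conjugation by a diagonal sign matrix. Consider an embedded cycle of $\calG$ of diameter at most $R$. It has $m\leq W^C$ edges, with labels $A_1,\dots,A_m$. The partial products $P_j=A_1\cdots A_j$ satisfy $\|P_j^{\pm1}\|\leq e^R\leq W^C$ and $P_0=P_m=I$. If $A'_1,\dots,A'_m$ are the corresponding labels for $\Lambda'$, then
\[
A'_1\cdots A'_m=\prod_{j=1}^m\Big(I+P_{j-1}(A'_j-A_j)P_j^{-1}\Big).
\]
Therefore $\|A'_1\cdots A'_m-I\|\leq(1+\delta e^{2R})^m-1$, which is less than $\varepsilon$ if $C_1$ is large enough in terms of $n$. But $A'_1\cdots A'_m=g_i'^{-1}\gamma'g'_i$ for some $\gamma'\in\Lambda'$, and $g'_io$ lies in the thick part for $\Lambda'$. By Lemma~\ref{lem:counts}, $\gamma'=1$.

Proposition~\ref{prop:simply} now gives $\ker\theta\subset\ker\theta'$, and by symmetry the two kernels are equal. So $\Lambda\cong\Lambda'$, and these lattices are conjugate by Mostow--Prasad rigidity.
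\prfend

\section{Manifolds with given symmetries}

Let $n\geq4$. If $\Isom M\cong G$, then $M/G=\Hn/\Lambda$, and $\pi_1M$ is the kernel of an epimorphism $\Lambda\to G$. By Theorem~\ref{teo:orbifolds} and \eqref{eq:rank}, there is a constant $C_2=C_2(n)$ such that
\begin{equation}\label{eq:upper}
\rho_G(V)\leq W^{CW}\,|G|^{C_0W}\leq\big(W|G|\big)^{C_2W}\qquad\text{whenever }W\geq\max\{2,\,V/|G|\}.
\end{equation}

\prf{Theorem~\ref{teo:count}}
For the upper bound, take $W=V/|G|$ in \eqref{eq:upper}.

For the lower bound, fix a building block, of volume $v$, and suppose that $V\geq\max\{6v,4v^2\}\,|G|\rk G$. The integer $k=\lfloor V/(v|G|)\rfloor$ is at least $6\rk G$, and $k|G|\geq V/(2v)\geq V^{1/2}$. Proposition~\ref{prop:many} gives
\[
\rho_G(V)\geq(k|G|)^{k/6}\geq V^{k/12}\geq V^{\,V/(24v|G|)}.
\]
\prfend

\begin{rem}
The lower bound holds in every dimension $n\geq2$, within any large commensurability class, and counting only manifolds on which $G$ acts freely. The constants then depend on the class.
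\end{rem}

\prf{Corollary~\ref{cor:generic}}
By Theorem~\ref{teo:count} for the trivial group, there are at least $V^{cV}$ manifolds of volume at most $V$, for large $V$. By \eqref{eq:rank}, their isometry groups have order at most $C_0V$. There are at most $\exp(O(\log^3V))$ groups of order at most $C_0V$, by a theorem of Pyber \cite{Py}.

Fix $k$, and apply \eqref{eq:upper} with $W=V/k$ to each of these groups that has order greater than $k$. For large $V$, the number of manifolds of volume at most $V$ with $|\Isom M|>k$ is at most
\[
\exp(O(\log^3V))\,(C_0V^2)^{C_2V/k}\leq V^{3C_2V/k}.
\]
Any $k>3C_2/c$ has the required property.
\prfend

\end{document}
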